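# Sharp lower bounds for the k-plane transform and optimal stability for the adjoint Finner inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bennett and Oh proved a qualitative stability theorem for the adjoint Finner inequality. They deduced that the constant 1 in the Bennett–Tao lower bound for the $k$-plane transform can be improved by an unspecified amount. We make both results sharp. For the $k$-plane transform we find the best constant and all extremisers, for every $1\le k<d$ and $0<p<1$. For the adjoint Finner inequality we determine the deficit up to constant factors and obtain the optimal stability exponent $1/2$. The proof of the first result also gives the Baernstein–Loss conjecture for $1<q\le 1+d/2$, and an isoperimetric inequality for shadows of measurable sets.

## 1. Known and new results

### 1.1 The k-plane transform

Let $1\le k<d$. Let $G$ be the Grassmannian of $k$-dimensional subspaces of $\mathbb R^d$, with invariant probability measure $dF$. For $f\ge0$ put
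$$Tf(F,y)=\int_F f(y+z)\,dz,\qquad F\in G,\ y\in F^\perp .$$
We assume the scaling relation $d/p=k+(d-k)/q$ and write
$$M_t(f)=\Big(\int_G\|Tf(F,\cdot)\|_{L^q(F^\perp)}^t\,dF\Big)^{1/t},$$
with $M_0$ the geometric mean. Thus $M_t$ is nondecreasing in $t$, and $M_q(f)=\|Tf\|_q$.

For $0<p<1$, Bennett and Tao [BT, Theorem 8.7] proved $M_q(f)\ge\|f\|_p$ and asked for the best constant [BT, Question 10.4]. The best result I know of is due to Bennett and Oh [BO, Theorem 1.10]: $M_0(f)\ge e^{D}\|f\|_p$ for some unspecified $D>0$.

**Theorem A.** *Let $0<q<1$, and set*
$$\lambda=\frac d{2(1-q)},\qquad K=\frac{\Gamma(\lambda+1)^{1-k/d}\,\Gamma(\lambda+1-\frac d2)^{k/d}}{\Gamma(\lambda+1-\frac k2)} .$$
*For every $t\ge-\lambda q$ and every measurable $f\ge0$,*
$$M_t(f)\ge K^{(1-q)/q}\,\|f\|_p .$$
*If $0<\|f\|_p<\infty$, equality holds if and only if*
$$f(x)=c\,\big(R^2-|x-x_0|^2\big)_+^{\frac{d-k}{2(1-p)}}\quad\text{a.e.}$$
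*for some $c,R>0$ and $x_0\in\mathbb R^d$.*

The case $t=q$ answers the question of Bennett and Tao. The case $t=0$ shows that the optimal constant in the Bennett–Oh theorem is $D=\frac{1-q}{q}\log K$. Negative $t$ gives stronger inequalities. For example, in the plane the sharp bound with $q=1/2$ is
$$\|Tf\|_{1/2}\ge\frac{4\sqrt2}{3\sqrt\pi}\,\|f\|_{2/3}.$$

### 1.2 The adjoint Finner inequality

Let $d\ge2$, and let $(\Omega,\mu)$ be the product of $\sigma$-finite spaces $(\Omega_i,\mu_i)$, $1\le i\le d$. Let $S_1,\dots,S_m\subseteq\{1,\dots,d\}$, with coordinate projections $P_j:\Omega\to\Omega_{S_j}$. As in [BO], assume that the sets $I_i=\{j:i\in S_j\}$ are distinct, that $0<p<1$, and that positive numbers $c_j,\theta_j,p_j$ satisfy
$$\sum_{j\in I_i}c_j=1\ \text{ for all } i,\qquad \sum_j\theta_j=1,\qquad c_j\Big(\frac1p-1\Big)=\theta_j\Big(\frac1{p_j}-1\Big).$$
Let $f\ge0$ have marginals $f_j=(P_j)_*f$ with $0<\|f_j\|_{p_j}<\infty$. The adjoint Finner inequality [BT] states that
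$$\delta(f):=1-\frac{\|f\|_p}{\prod_j\|f_j\|_{p_j}^{\theta_j}}\ge0 .$$

A *box* is a set $E=E_1\times\dots\times E_d$ with $0<\mu_i(E_i)<\infty$. The main theorem of Bennett and Oh [BO, Theorem 1.4] says that if $\delta(f)$ is small, then $f$ and its marginals are close to $c1_E$ and its marginals, for some box $E$. They note that their proof gives a power rate which is unlikely to be optimal, and they raise the problem of finding the best exponent. Sharp rates are known for the forward inequalities; see [EFKY], [BO, Theorem 1.1], [Am] and [AF].

Define the following probability densities on $\Omega$, taken to be $0$ where $f=0$:
$$\tau_0=\frac{f^p}{\|f\|_p^p},\qquad \tau_j=\frac{f\cdot(f_j\circ P_j)^{p_j-1}}{\|f_j\|_{p_j}^{p_j}}\quad(1\le j\le m).$$
Write $H(a,b)=\|\sqrt a-\sqrt b\|_2$ and $u_E=1_E/\mu(E)$, and set
$$\mathcal D(f)=\inf_{E\text{ a box}}\ \max_{0\le j\le m}H(\tau_j,u_E).$$

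**Theorem B.** *There is a constant $C$, depending only on the sets $S_j$ and the exponents, such that*
$$C^{-1}\mathcal D(f)^2\le\delta(f)\le C\,\mathcal D(f)^2. \tag{1}$$
*Moreover, there are a box $E$ and $c>0$ such that*
$$\frac{\|f-c1_E\|_p}{\|f\|_p}+\sum_{j=1}^m\frac{\big\|(P_j)_*|f-c1_E|\big\|_{p_j}}{\|f_j\|_{p_j}}\le C\,\delta(f)^{1/2}. \tag{2}$$
*The exponent $1/2$ is optimal whenever some $\Omega_i$ contains two disjoint sets of positive finite measure.*

Besides giving the optimal rate, (2) strengthens [BO] by placing the absolute value inside the marginal.

### 1.3 Two further results

**Theorem C.**

(i) *Let $1<q\le1+d/2$, and set*
$$\ell=\frac d{2(q-1)},\qquad K=\frac{\Gamma(\ell+\frac k2)}{\Gamma(\ell)^{1-k/d}\,\Gamma(\ell+\frac d2)^{k/d}}.$$
*Then $M_t(f)\le K^{(1-q)/q}\|f\|_p$ for all $t\le\ell q$, and in particular for $t=q$. Equality holds for $f=c\,(R^2+|x-x_0|^2)^{-\frac{d-k}{2(p-1)}}$. If $q<1+d/2$, these are the only nonnegative extremisers.*

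(ii) *Let $A\subset\mathbb R^d$ be measurable with $0<|A|<\infty$, and let $A_F=\{y\in F^\perp:T1_A(F,y)>0\}$. With $\omega_n$ the volume of the unit ball in $\mathbb R^n$,*
$$\Big(\int_G|A_F|^{-d/2}dF\Big)^{-2/d}\ge\omega_{d-k}\Big(\frac{|A|}{\omega_d}\Big)^{1-k/d}.$$
*Equality holds if and only if $A$ is a ball up to a null set.*

Baernstein and Loss [BL] conjectured the case $t=q$ of (i) for $1<q\le d+1$. They proved it for $q=2$, and for $k=2$ with integer $q$. The endpoint $q=d+1$ is due to Christ [C] for $k=d-1$ and to Drouot [D] in general. Our argument does not reach $1+d/2<q<d+1$.

For convex bodies, Milman and Yehudayoff [MY] proved the inequality in (ii) with the stronger exponent $-d$. For compact sets they treated one-dimensional projections and announced the geometric-mean version [MY, §8.1]. Karasev, Petrunin and Plakhov [KPP] proved the arithmetic-mean version for ordinary projections, leaving its equality case for Borel sets open. Since $A_F$ lies in the projection of $A$, part (ii) settles that case.

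The proof of Theorems A and C uses optimal transport, in the tradition of Barthe [B] and Cordero-Erausquin–Nazaret–Villani [CNV]. We restrict a single Brenier map to every affine $k$-plane, and then average its minors by the Furstenberg–Tzkoni formula.

## 2. The transport inequality

### 2.1 A unified statement

Let $0\le q\le1+d/2$ with $q\ne1$, and put
$$s=1-q,\qquad \epsilon=\operatorname{sign}s,\qquad \lambda=\frac d{2s},\qquad p=\frac{dq}{d-ks}.$$
Then either $\lambda\ge d/2$ or $\lambda\le-1$. We have
$$p\Big(1-\frac{ks}d\Big)=q,\qquad \lambda-\frac k2=\frac{d-k}{2(1-p)},\qquad p\Big(\lambda-\frac k2\Big)=\lambda q=\lambda-\frac d2. \tag{3}$$
When $q=0$ we take $f$ to be an indicator function and use the convention $0^0=0$.

On $U=\{z\in\mathbb R^d:1+\epsilon|z|^2>0\}$ define
$$W(z)=(1+\epsilon|z|^2)^{-\lambda-1}.$$
For $n\le d$ let $Z_n=\int_{U\cap\mathbb R^n}W$. The beta integral gives
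$$Z_n=\pi^{n/2}\frac{\Gamma(\lambda+1-\frac n2)}{\Gamma(\lambda+1)}\quad(\epsilon=1),\qquad Z_n=\pi^{n/2}\frac{\Gamma(-\lambda)}{\Gamma(\frac n2-\lambda)}\quad(\epsilon=-1).$$
Set $K=Z_d^{k/d}/Z_k$. This agrees with the constants in Theorems A and C(i), and it equals $\omega_{d-k}\,\omega_d^{k/d-1}$ when $q=0$.

The map $\chi(u)=u/\sqrt{1-\epsilon|u|^2}$ is a diffeomorphism from $V=\{1-\epsilon|u|^2>0\}$ onto $U$. Its inverse is $z\mapsto z/\sqrt{1+\epsilon|z|^2}$, and in dimension $n$ its Jacobian is $(1-\epsilon|u|^2)^{-n/2-1}$. Hence
$$\int_{\mathbb R^n}(1-\epsilon|u|^2)_+^{\lambda-n/2}\,du=Z_n, \tag{4}$$
and $\chi$ pushes the probability density $\rho_*=Z_d^{-1}(1-\epsilon|u|^2)_+^{\lambda-d/2}$ forward to $W/Z_d$.

**Proposition 1.** *Suppose that $\rho=f^p$ is a probability density, and let $N(F)=\int_{F^\perp}Tf(F,y)^q\,dy$. Then*
$$\int_GN(F)^{-\lambda}\,dF\le K^{-d/2}. \tag{5}$$
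*Equality holds if $\rho$ is the image of $\rho_*$ under a map $u\mapsto x_0+Ru$ with $R\neq0$. For $q\ne1+d/2$, equality holds only then.*

By homogeneity and (3), this gives Theorems A and C(i) for $t=-\lambda q$. By scaling, $q=0$ gives Theorem C(ii). The other values of $t$, with their equality cases, follow because $M_t$ is monotone in $t$ and $N$ is constant for radial functions. Functions with $\|f\|_p=\infty$ in Theorem A are handled by truncation.

### 2.2 Two classical tools

**Brenier–McCann theorem** ([M1], [M2, §4]). Let $\rho$ be a probability density on a Euclidean space and $\nu$ a probability measure on it. There is a convex function $\psi$ whose gradient pushes $\rho$ to $\nu$, and $\nabla\psi$ is unique $\rho$-a.e. No moment assumption is needed.

If $\nu$ has a density $\rho'$, then at $\rho$-almost every $x$ the map $\nabla\psi$ is differentiable relative to its domain, its derivative $D^2\psi(x)$ is symmetric positive definite, and
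$$\rho(x)=\rho'(\nabla\psi(x))\det D^2\psi(x),\qquad \nabla\psi^*(\nabla\psi(x))=x.$$
Here $\psi^*$ is the Legendre transform.

**Furstenberg–Tzkoni formula** [FT]. Let $P_F$ be the orthogonal projection onto $F$. For a positive definite matrix $B$, let $B_F=P_FB|_F$ and
$$J_F(B)=(\det B)^{k/2}(\det B_F)^{-d/2}.$$
Then
$$\int_GJ_F(B)\,dF=1. \tag{6}$$
This is the identity $\int_G|\mathcal E\cap F|^d\,dF=\omega_k^d\,\omega_d^{-k}|\mathcal E|^k$ for the ellipsoid $\mathcal E=\{\langle Bx,x\rangle\le1\}$.

### 2.3 Proof of (5)

Let $\zeta=\nabla\psi$ push $\rho$ to $W/Z_d$, and let $B=D^2\psi$. Choose a Borel set $X\subseteq\{f>0\}$ of full $\rho$-measure on which all the pointwise statements above hold. In particular,
$$W(\zeta)\det B=Z_d\,\rho\quad\text{on }X. \tag{7}$$
We may assume that $f$ is Borel and vanishes off $X$, since this changes no $N(F)$. For $F\in G$ and $x\in X$ put
$$\kappa_F(x)=Z_k^{-1}\,W(P_F\zeta(x))\det B_F(x)>0 .$$

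**Step 1: restriction to a plane.** Let $L=y+F$. For distinct $x,x'\in X\cap L$, convexity of $\psi$ and $B(x)>0$ give
$$\langle\zeta(x')-\zeta(x),x'-x\rangle>0.$$
Since $x'-x\in F$, the map $P_F\zeta$ is injective on $X\cap L$.

This map is differentiable relative to $X\cap L$ at every point, with derivative $B_F$. It is therefore Lipschitz on each of countably many measurable pieces of $X\cap L$. The area formula shows that
$$(P_F\zeta)_\#\big(\kappa_F\,dx|_{X\cap L}\big)\le Z_k^{-1}W\,dz|_{U\cap F},\qquad\text{so}\qquad\int_{X\cap L}\kappa_F\le1. \tag{8}$$

**Step 2: Hölder's inequality on each plane.** With all integrals over $X\cap L$,
$$\int f^q\kappa_F^{s}\le\Big(\int f\Big)^q\Big(\int\kappa_F\Big)^{1-q}\qquad(0\le q<1),$$
$$\Big(\int f\Big)^q\le\Big(\int f^q\kappa_F^s\Big)\Big(\int\kappa_F\Big)^{q-1}\qquad(q>1).$$
Let $\gtrless$ mean $\ge$ when $q<1$ and $\le$ when $q>1$. Using (8) and integrating in $y$ gives
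$$N(F)\gtrless\int_Xf^q\kappa_F^s\,dx. \tag{9}$$

**Step 3: an identity.** On $X$ define
$$\beta_F=J_F(B),\qquad \gamma_F=J_F(I+\epsilon\,\zeta\otimes\zeta)=\frac{(1+\epsilon|\zeta|^2)^{k/2}}{(1+\epsilon|P_F\zeta|^2)^{d/2}}.$$
Since $1/\lambda=2s/d$,
$$\beta_F^{-1/\lambda}=\frac{(\det B_F)^s}{(\det B)^{ks/d}},\qquad \gamma_F^{1+1/\lambda}=\frac{W(P_F\zeta)^s}{W(\zeta)^{ks/d}}.$$
By (7), the product of these two quantities is $K^{-s}\rho^{-ks/d}\kappa_F^s$. By (3), $\rho^{1-ks/d}=f^q$. Hence
$$f^q\kappa_F^s=K^s\,(\beta_F/\gamma_F)^{-1/\lambda}\,\gamma_F\,\rho. \tag{10}$$

**Step 4: Jensen's inequality.** The law of $\zeta$ under $\rho$ is rotation invariant, so $\int\gamma_F\rho$ does not depend on $F$. By (6), its average over $F$ is 1. Thus
$$\mathbb P_F=\gamma_F\,\rho\,dx$$
is a probability measure for every $F$. Again by (6), the positive function $e(F)=\int\beta_F\,\rho$ satisfies $\int_Ge=1$.

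The function $v\mapsto v^{-1/\lambda}$ is convex if $\lambda>0$ and concave if $\lambda\le-1$. For each $F$ with $e(F)<\infty$, combining (9), (10) and Jensen's inequality gives
$$N(F)\gtrless K^s\int(\beta_F/\gamma_F)^{-1/\lambda}\,d\mathbb P_F\gtrless K^se(F)^{-1/\lambda}. \tag{11}$$
In both cases it follows that $N(F)^{-\lambda}\le K^{-d/2}e(F)$. Integrating over $G$ proves (5). ∎

## 3. The equality cases in Proposition 1

### 3.1 The bound is attained

For $q=0$, every shadow of a ball of volume 1 has measure $K$, so equality holds.

For $q>0$, let $f_*=(1-\epsilon|x|^2)_+^{\lambda-k/2}$. By (3), (4) and scaling,
$$\int f_*^p=Z_d,\qquad Tf_*(F,y)=Z_k\,(1-\epsilon|y|^2)_+^{\lambda}.$$
The beta integral gives $\int_{\mathbb R^{d-k}}(1-\epsilon|y|^2)_+^{\lambda-d/2}dy=Z_d/Z_k$. Therefore
$$\|Tf_*(F,\cdot)\|_q^q=Z_dZ_k^{-s}=K^s\|f_*\|_p^q.$$
After normalisation this is equality in (5). Translations and dilations preserve it.

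### 3.2 Uniqueness

Suppose that equality holds in (5) and $\lambda\ne-1$. Then for almost every $F$ we have $0<N(F)<\infty$ and equality throughout (11). Fix such an $F$. On $(X,\mathbb P_F)$ consider the random variables
$$y=P_{F^\perp}x,\qquad \xi=P_F\zeta,\qquad \eta=\frac{P_{F^\perp}\zeta}{w(\xi)},\qquad\text{where } w(\xi)=\sqrt{1+\epsilon|\xi|^2}.$$

**(a) $y$ and $\xi$ are independent.** The function $v^{-1/\lambda}$ is strictly convex or strictly concave, so $\beta_F/\gamma_F$ is a.e. constant. By (10), $\mathbb P_F$ is then proportional to $f^q\kappa_F^s\,dx$.

Equality in (9) forces $\int_{X\cap L}\kappa_F=1$ on almost every plane $L=y+F$ with $Tf(F,y)>0$. If $q>0$, it also forces $f=Tf(F,y)\,\kappa_F$ a.e. on $X\cap L$. In every case, including $q=0$, we obtain
$$\mathbb P_F=N(F)^{-1}\,Tf(F,y)^q\,\kappa_F\,dx .$$
So the conditional law of $x$ given $y$ is $\kappa_F\,dx|_{X\cap L}$. Both measures in (8) now have mass 1, so they are equal. Hence the conditional law of $\xi$ given $y$ is $Z_k^{-1}W\,dz$, which does not depend on $y$.

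**(b) $\eta$ and $\xi$ are independent.** Under $\mathbb P_F$, the density of $\zeta$ on $U$ is
$$Z_d^{-1}(1+\epsilon|\zeta|^2)^{k/2-\lambda-1}(1+\epsilon|\xi|^2)^{-d/2}.$$
Change variables to $(\xi,\eta)\in(U\cap F)\times(U\cap F^\perp)$. The Jacobian is $w(\xi)^{d-k}$, and
$$1+\epsilon|\zeta|^2=(1+\epsilon|\xi|^2)(1+\epsilon|\eta|^2). \tag{12}$$
So the joint density of $(\xi,\eta)$ is positive and factorises.

**(c) $y$ is a function of $\eta$.** Almost surely $x=\nabla\psi^*(\zeta)$, and hence
$$y=\nabla_\eta\Big[\,w(\xi)^{-1}\psi^*\big(\xi+w(\xi)\eta\big)\Big].$$
For fixed $\xi$, the expression in brackets is convex in $\eta$. By (a) and (b), for almost every $\xi$ its gradient pushes the law of $\eta$ to the law of $y$. By uniqueness in the Brenier–McCann theorem, this gradient does not depend on $\xi$, up to null sets.

**(d) Conclusion.** Let $\Phi=\nabla\psi^*\circ\chi$. This map is defined a.e. on $V$ and pushes $\rho_*$ to $\rho$. If $\zeta=\chi(u)$, then (12) gives $\eta=\chi(P_{F^\perp}u)$. So (c) says that, for almost every $F$, the vector $P_{F^\perp}\Phi(u)$ is a.e. a function of $P_{F^\perp}u$. Consequently
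$$\Phi(u+z)-\Phi(u)\in F$$
for almost every $(F,u,z)$ with $z\in F$ and $u,u+z\in V$.

By polar coordinates, the measure $dz\,dF$ on pairs with $z\in F$ is a multiple of $|z|^{k-d}dz$ on $\mathbb R^d$ times the uniform law on the subspaces containing $z$. Hence, for almost every $(u,u')\in V^2$, the vector $\Phi(u')-\Phi(u)$ lies in almost every $F$ containing $u'-u$. Since $k<d$, this means that
$$\Phi(u')-\Phi(u)=R(u,u')\,(u'-u)$$
for a scalar $R(u,u')$.

Almost every triple $u,u',u''$ is noncollinear. Adding the three identities around such a triangle shows that its three scalars coincide. Fixing a generic pair $u,u'$, we get $\Phi(u'')=x_0+Ru''$ for almost every $u''$. Finally, $R\ne0$ because $\rho$ is a density. This proves Proposition 1, and with it Theorems A and C. ∎

## 4. Proof of Theorem B

Implicit constants depend only on the sets $S_j$ and the exponents. We use Finner's inequality [F]: if $\sigma_j$ are probability densities on $\Omega_{S_j}$, then $\int\prod_j(\sigma_j\circ P_j)^{c_j}\le1$.

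The sets $I_i$ are distinct and have equal total weight, so
$$I_{i'}\setminus I_i\ne\emptyset\quad\text{whenever } i\ne i'. \tag{13}$$

We need three elementary facts.

* **(H1)** If $0\le\varphi\le1$, then $\int\varphi a\le2\int\varphi b+2H(a,b)^2$.
* **(H2)** If $\int a=1$ and $0<\int b<\infty$, then $H(a,b/\!\int b)\le2H(a,b)$.
* **(H3)** If positive weights $w_l$ sum to 1, then for all $a_l\ge0$ and all $i,j$,
$$\sum_lw_la_l-\prod_la_l^{w_l}\ge w_{\min}(\sqrt{a_i}-\sqrt{a_j})^2 .$$

The first two follow from the triangle inequality. For (H3), replace $w_{\min}(a_i+a_j)$ in the sum by $2w_{\min}\sqrt{a_ia_j}$ and apply the AM–GM inequality. This route to the stability of Hölder's inequality follows Aldaz [Al].

The next lemma is a form of [BO, Theorem 1.1]. We include a short proof.

**Lemma 2.** *Let $\sigma_j$ be probability densities on $\Omega_{S_j}$, and let $g=\prod_j(\sigma_j\circ P_j)^{c_j}$. If $\int g\ge1-\eta$ with $\eta<1$, then $H(g,h)^2\lesssim\eta$ for some product $h=h_1\otimes\dots\otimes h_d$ of probability densities.*

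*Proof.* We induct on $d$, allowing empty $S_j$ with $\sigma_j=1$. For $d=1$, normalise $g$.

For $d>1$, write $x=(x',x_d)$. For $j\in I_d$, factor $\sigma_j=\sigma_j'k_j$. Here $\sigma'_j$ is the marginal obtained by integrating out $x_d$, and $k_j$ is a probability density in $x_d$ which depends only on the coordinates in $S_j$. Then
$$g=g'\prod_{j\in I_d}k_j^{c_j},$$
where $g'$ is a product of the same type as $g$ in $d-1$ variables. By the Hölder and Finner inequalities, $1-\eta\le\int g\le\int g'\le1$. By induction, $H(g',h')^2\lesssim\eta$ for a product density $h'$.

Fact (H3) gives
$$\int g'\,H(k_j,k_l)^2\,dx'\lesssim\int g'-\int g\le\eta\qquad(j,l\in I_d), \tag{14}$$
where $H$ is taken in the variable $x_d$. By (H1), the bound $O(\eta)$ also holds with $h'$ in place of $g'$ on the left.

Fix $j\in I_d$ and regard $v=\sqrt{k_j}$ as an element of $L^2(h'\,d\mu)$. Let $\mathbb E_i$ denote averaging in $x_i$ against $h_i$, which is an orthogonal projection on this space. For each $i<d$, (13) provides $l\in I_d$ such that $k_l$ does not depend on $x_i$. Hence $\|v-\mathbb E_iv\|^2\lesssim\eta$. By telescoping, the function $\bar v(x_d)=\mathbb E_1\cdots\mathbb E_{d-1}v$ satisfies $\|v-\bar v\|^2\lesssim\eta$.

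A geometric mean lies between the least and greatest of its terms, so (14) gives $H(g,g'k_j)^2\lesssim\eta$. Thus consecutive members of the list
$$g,\qquad g'k_j,\qquad h'k_j,\qquad h'\bar v^2$$
are at distance $O(\sqrt\eta)$. Normalise the last one using (H2). ∎

Write $\delta=\delta(f)$. From now on let $\sigma_j=f_j^{p_j}/\|f_j\|_{p_j}^{p_j}=(P_j)_*\tau_j$, and let $g$ be as in Lemma 2. The relations between the exponents give the identity
$$(1-\delta)^p\,\tau_0=g^{1-p}\prod_{j=1}^m\tau_j^{p\theta_j}\quad\text{a.e.} \tag{15}$$

In Steps 1–3 we assume that $\delta$ is small. Otherwise the first inequality in (1) is trivial because $\mathcal D\le\sqrt2$, and (2) holds with any box and sufficiently small $c$.

**Step 1: all the $\tau_j$ are near one product density.** Apply (H3) to the geometric mean in (15) and integrate, using $\int g\le1$. This shows that $\int g\ge1-\delta/(1-p)$, and that $g,\tau_1,\dots,\tau_m$ are at mutual distance $O(\sqrt\delta)$. Their geometric mean is then within $O(\sqrt\delta)$ of each of them, and so is $\tau_0$. Lemma 2 gives a product density $h$ with
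$$H(\tau_j,h)^2\lesssim\delta\qquad(0\le j\le m). \tag{16}$$

**Step 2: each factor of $h$ is nearly uniform.** On $[0,\infty)$ use the metric $\Delta(a,b)=\min(1,|\log(a/b)|)$, with $\Delta(0,0)=0$ and $\Delta(0,b)=1$ for $b>0$. For functions on $\Omega$, write $a\approx b$ if $\int\Delta(a,b)^2h\lesssim\delta$. Up to changes of constants, this relation is transitive. It is preserved by fixed positive powers and by multiplication by a common positive function.

Since $a\,\Delta(a,b)^2\lesssim(\sqrt a-\sqrt b)^2$, (16) gives $h\approx\tau_0\approx\tau_j$. In particular $\int_{\{f=0\}}h\lesssim\delta$. On $\{f>0\}$, the ratio $\tau_j/\tau_0$ is a constant multiple of
$$\tau_0^{(1-p)/p}\big/(f_j\circ P_j)^{1-p_j}.$$
It follows that $h\approx\tau_0\approx b_j\circ P_j$, where $b_j$ is a constant multiple of a power of $f_j$.

Fix $i$. Since $d\ge2$, (13) provides $j$ with $i\notin S_j$. Then
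$$h_i\approx\frac{b_j\circ P_j}{\prod_{l\ne i}h_l},$$
and the right side does not depend on $x_i$. By Fubini's theorem there is a constant $t_i$ with
$$\int\Delta(h_i,t_i)^2\,h_i\,d\mu_i\lesssim\delta .$$
For small $\delta$ we have $t_i>0$, and $E_i=\{\Delta(h_i,t_i)<1\}$ has positive finite measure. Pointwise,
$$\big(\sqrt{h_i}-\sqrt{t_i}\,1_{E_i}\big)^2\lesssim\Delta(h_i,t_i)^2h_i.$$
By (H2), $H(h_i,u_{E_i})\lesssim\sqrt\delta$. Let $E=\prod_iE_i$. Then $H(h,u_E)\le\sum_iH(h_i,u_{E_i})$, so (16) yields
$$H(\tau_j,u_E)^2\lesssim\delta\qquad(0\le j\le m). \tag{17}$$
This proves the first inequality in (1).

**Step 3: proof of (2).** Multiplying the measures $\mu_i$ by constants changes neither $\delta$, nor the distances in (17), nor the ratios in (2). So we may assume $\mu_i(E_i)=1$ and, by homogeneity, $\|f\|_p=1$. We take $c=1$.

Let $Q=\{x\in E:\frac12\le f(x)\le2\}$. From (17) with $j=0$, and then from (H1),
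$$\int_Q|f-1|^2+\mu(E\setminus Q)\lesssim\delta,\qquad\int_{Q^c}\tau_j\lesssim\delta\quad(0\le j\le m).$$
We have $|f-1_E|\le a+b$, where $a=|f-1|1_Q+1_{E\setminus Q}$ and $b=f1_{Q^c}$.

The function $a$ and its marginals are supported on sets of measure 1. Hence $\|a\|_p$ and $\|(P_j)_*a\|_{p_j}$ are at most $\|a\|_1\lesssim\sqrt\delta$.

Next, $\|b\|_p^p=\int_{Q^c}\tau_0\lesssim\delta$. By Jensen's inequality,
$$\frac{\|(P_j)_*b\|_{p_j}}{\|f_j\|_{p_j}}=\Big(\int\Big(\frac{(P_j)_*b}{f_j}\Big)^{p_j}\sigma_j\Big)^{1/p_j}\le\int\frac{(P_j)_*b}{f_j}\,\sigma_j=\int_{Q^c}\tau_j\lesssim\delta .$$

Finally, $f_j\ge\frac12(P_j)_*1_Q$ and $(P_j)_*1_Q\le1$. Therefore $\|f_j\|_{p_j}^{p_j}\ge2^{-p_j}\mu(Q)\gtrsim1$. The quasi-triangle inequality now gives (2).

**Step 4: the second inequality in (1).** Let $E$ be any box, normalised so that $\mu_i(E_i)=1$, and let $r=\max_jH(\tau_j,u_E)$. Taking marginals does not increase $H$. So each of the functions $a=\tau_j$ and $a=\sigma_j\circ P_j$ satisfies
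$$\int_E(\sqrt a-1)^2\le r^2,\qquad\int_E(a-1)\ge-r^2 .$$
For any fixed positive exponents $w_l$ there is $C$ such that, for all $a_l\ge0$,
$$\prod_la_l^{w_l}\ge1+\sum_lw_l(a_l-1)-C\sum_l(\sqrt{a_l}-1)^2 .$$
This follows from Taylor's theorem if all $a_l\in[\frac12,2]$. Otherwise the right side is negative once $C$ is large.

Apply this to the right side of (15) and integrate over $E$. We obtain $(1-\delta)^p\ge1-O(r^2)$, so $\delta\lesssim r^2$. Taking the infimum over $E$ completes the proof of (1).

**Step 5: optimality.** Take a box $E$ in which some $E_i$ is the union of two disjoint sets $E',E''$ of positive measure. For small $t>0$ let
$$f=1_E\cdot\big(1+t\,1_{E'}(x_i)\big).$$
Then $\mathcal D(f)=O(t)$, so $\delta(f)=O(t^2)$ by (1).

The function $f$ takes the values $1$ and $1+t$ on two sets of fixed positive measure. A multiple of an indicator function takes only one nonzero value, so it differs from $f$ by at least $t/2$ throughout one of these sets. Thus, for every box and every $c$, the first term of (2) is at least a fixed multiple of $t$. No exponent larger than $1/2$ is possible. ∎
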